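\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmmain}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The anisotropic affine normal flow]
{Limit shapes and the sharp rate of collapse for the anisotropic affine normal flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every forward or backward limit shape of the anisotropic affine normal flow in $\R^n$, $n\geq3$, is the $\ell_2$-sum of a ball and a self-similar solution in a subspace. We also find the sharp rate at which a solution can collapse as it disappears.
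\end{abstract}

\maketitle

\section{Introduction}
We work in $\R^n$, $n\geq 3$, with unit ball $B$, unit sphere $\Sp$ and volume $V$. Let $\mathcal{K}$ be the class of convex bodies with smooth boundary and positive Gauss curvature, and let $\mathcal{K}_0$ consist of those that have the origin as an interior point. The support function $h_K(u)=\max_{x\in K}x\cdot u$ is regarded as a function on all of $\R^n$. For a function $y$ on $\Sp$ put $\rr[y]_{ij}=y_{ij}+y\delta_{ij}$, with covariant derivatives taken in an orthonormal frame. If $K\in\mathcal K$, then $\rr=\rr[h_K]$ is positive definite, and $F_K=\det\rr$ is the reciprocal of the Gauss curvature.

Fix a smooth positive function $f$ on $\Sp$, called the \emph{weight}, and extend it to be homogeneous of degree zero. A family $\{K_t\}\subset\mathcal K$ solves the \emph{anisotropic affine normal flow} if
\begin{equation}\label{e: flow}
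\partial_t h=-\left(\frac{f}{F}\right)^{\frac{1}{n+1}}\qquad\text{on }\Sp .
\end{equation}
By a theorem of Andrews \cite{A00}, each body in $\mathcal K$ generates a unique solution, which contracts to a point in finite time. We always place that point at the origin and that time at $t=0$. Solutions are then defined on an interval $(t_0,0)$, and they are \emph{ancient} when $t_0=-\infty$. The self-similar solutions are the dilates of the solutions of the centro-affine Minkowski problem $h^{n+1}F=f$.

For constant $f$ both ends of the flow are understood. The forward limit is an ellipsoid \cite{A96}. Compact ancient solutions are ellipsoids, as was shown by Loftin and Tsui \cite{LT} and, in the plane, by Chen \cite{Chen} and Ivaki \cite{Iv}. For weighted flows by a power $\alpha$ of the Gauss curvature, Andrews \cite{A00} obtained self-similar limits when $\frac1{n+1}<\alpha\leq\frac1{n-1}$. The flow (\ref{e: flow}) is the missing endpoint of this range, and there the conclusion fails: by the obstruction of Chou and Wang \cite{CW}, some weights admit no self-similar solution. One therefore has to ask how fast the bodies can degenerate, and what their shape is when they do. Curves are studied in \cite{ACW,CZ}, and blow-up for the stationary equation in \cite{LW,JLW}. Below the endpoint, Andrews and Rajpal \cite{AR} prevent degeneration in the isotropic case by modifying the flow. As far as we know, both questions have remained open for (\ref{e: flow}) when $n\geq3$. We answer them with no assumption on the weight or on the initial body beyond those above.

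Let $E\subseteq\R^n$ be a subspace of dimension $k\geq1$. An \emph{$E$-profile} is a convex body $N\subset E$, of class $\mathcal K_0$ relative to $E$, such that
\[h_N^{k+1}F_N=f\qquad\text{on }\Sp\cap E.\]
Here $F_N$ is computed in $E$, and $F_N=1$ if $k=1$. We write $N\oplus_2B$ for the body in $\R^n$ with support function
\[\left(h_N(u')^2+|u''|^2\right)^{\frac12},\qquad u=u'+u''\in E\oplus E^\perp.\]
For $k=n$ this is $N$, and for $k=1$ it is a union of two half-ellipsoids with a common equator. Finally, set
\[R_3(s)=(s\log s)^{\frac13},\qquad R_n(s)=s^{\frac{n-1}{2n}}\quad(n\geq4).\]

\begin{thmmain}
Let $\{K_t\}$ solve (\ref{e: flow}). Statements (1) and (2) hold as $t\to0$ and, if the solution is ancient, also as $t\to-\infty$.
\begin{enumerate}
\item The volume $V(K_t)$ is comparable to $|t|^{\frac{n+1}2}$, and
\[\frac{\diam K_t}{V(K_t)^{1/n}}=O\Big(R_n\big(\big|\log|t|\big|\big)\Big).\]
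\item Every sequence of times approaching the given end has a subsequence $\{t_j\}$ for which there are $\Phi_j\in GL(n)$, a subspace $E$ and an $E$-profile $N$ with $\Phi_jK_{t_j}\to N\oplus_2B$ in the Hausdorff distance.
\item For $f=2-u_n^2$ on $\Sp$, the solution starting from a ball attains the rate in (1) as $t\to0$, up to a constant factor. Moreover, for each $k<n$ there are a weight and a solution whose forward limits in (2) have $\dim E=k$ and cannot be represented with a subspace of smaller dimension.
\end{enumerate}
\end{thmmain}

The limits with $k=1$ are in general not $C^2$. We do not claim that the limit in (2) is independent of the subsequence.

The proof starts as in Ivaki's treatment of the isotropic planar flow \cite{Iv}: a Harnack estimate bounds the ratio of the speed to the support function, and a monotone affine surface area makes the squared gradient of this ratio integrable in time. A new difficulty is that the linear maps which normalize a collapsing body also act on $f$, and the transformed weights have no common modulus of continuity. We therefore prove a spectral gap that needs only upper and lower bounds on the weight. It shows that $h^2$ is nearly quadratic in the long directions of the body, which gives (2). It also shows that the longest axis is driven, up to quadratic errors, by a second derivative of the transformed weight, which gives (1) and (3).

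In Sections 2--4, positive constants $c,C$ depend only on $n$, $\min f$ and $\max f$. We write $X\approx Y$ for $cY\leq X\leq CY$.

\section{Harnack estimate}
Put $S=-\partial_th$ and $q=S/h$. The function $\varphi=h^2/2$ satisfies $\det D^2\varphi=h^{n+1}F$ on $\Sp$, so
\begin{equation}\label{e: q}
q^{n+1}=\frac{f}{\det D^2\varphi}.
\end{equation}
If $A\in GL(n)$, then $A^{-1}K_t$ has support function $h\circ A^{-T}$. By (\ref{e: q}), it solves the flow with weight $f\circ A^{-T}$ in the time variable $|\det A|^{-\frac2{n+1}}t$. This change preserves the ranges of $f$ and of $|t|q$.

The following estimate is due to Andrews \cite{A94}.

\begin{proposition}\label{prop: harnack}
Let $\theta=\frac{n-1}{2n}$ and $t_1>t_0$. Then $(t-t_1)^{\theta}S$ is non-decreasing on $(t_1,0)$.
\end{proposition}
\begin{proof}
The function $p=\partial_t\log S=\frac1{n+1}\tr(\rr^{-1}\rr[S])$ satisfies
\[\partial_tp-\frac{\rr^{ij}(Sp_{ij}+2S_ip_j)}{n+1}=p^2+\frac{\tr\big((\rr^{-1}\rr[S])^2\big)}{n+1}\geq\frac{p^2}{\theta}.\]
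The maximum principle gives $p\geq-\theta/(t-t_1)$.
\end{proof}

Define a positive definite matrix $A_t$, the normalized body and the normalized weight by
\[A_t^2=\frac1{V(K_t)}\int_{K_t}x\otimes x\,dx,\qquad \tilde K_t=A_t^{-1}K_t,\qquad\tilde f_t=f\circ A_t^{-1}.\]
A tilde marks quantities formed from the pair $(\tilde K_t,\tilde f_t)$.

\begin{proposition}\label{prop: bounds}
For $t_0/2<t<0$ we have
\[V(K_t)\approx\det A_t\approx|t|^{\frac{n+1}2},\qquad |t|q\approx1,\qquad cB\subset\tilde K_t\subset CB,\qquad\tilde F\approx1.\]
\end{proposition}
\begin{proof}
By John's theorem, $K_t$ lies between two ellipsoids of comparable volume. Let the inner one move with the constant weight $\max f$ and the outer one with $\min f$. Their lifespans are comparable to $V(K_t)^{\frac2{n+1}}$, so the comparison principle gives the estimate for $V(K_t)$.

After a linear change of variables we may assume that $t=-1$ and $\diam K_{-2}\leq C$. We claim that
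\begin{equation}\label{e: displacement}
h(u,s)-h(u,s+\tfrac12)\geq c\qquad(u\in\Sp,\ s=-2,-1).
\end{equation}
We use Calabi's affine sphere as a barrier, as in \cite{LT}. Let
\[W_r=\left\{x\in(0,\infty)^n:\ x_1\cdots x_n\geq\gamma r^{\frac{n+1}2}\right\},\qquad r>0.\]
The boundary of $W_r$ is an orbit of the positive diagonal subgroup of $SL(n)$, so $|h|^{n+1}F=c_n\gamma^2r^{n+1}$ on it. Its inward speed with respect to $r$ is $\frac{n+1}{2nr}|h|$. Hence, for a suitable $\gamma\approx1$, it moves by the flow with constant weight $\frac12\min f$.

Choose Euclidean coordinates in which $K_s\subset[\delta,C+\delta]^n$ and the supporting hyperplane with outer normal $u$ is $\{x_1=\delta\}$. Then $K_{s+r}$ lies in the interior of $W_r$ for small $r>0$, and a first contact is impossible. Thus $x_1\geq c$ on $K_{s+1/2}$, and letting $\delta\to0$ proves (\ref{e: displacement}).

Since the origin lies in $K_{-1/2}$, we get $cB\subset K_{-1}\subset CB$. Proposition \ref{prop: harnack} with $t_1=-2$ gives
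\[\tfrac12S(u,-1)\leq\int_{-1}^0S\,ds=h(u,-1),\qquad c\leq\int_{-2}^{-1}S\,ds\leq2S(u,-1).\]
Therefore $|t|q\approx1$. We have also shown that some linear image of $K_t$ lies between $cB$ and $CB$. The matrix of second moments of that image is comparable to the identity, so $\tilde K_t$ satisfies the same kind of inclusions, and $\det A_t\approx V(K_t)$. Then $\tilde q\approx1$, and $\tilde F\approx1$ by (\ref{e: q}).
\end{proof}

\section{Centro-affine setting}
For $K\in\mathcal K_0$ and a weight $f$, define two probability measures on $\Sp$ by
\[d\mu=\frac{hF\,du}{nV},\qquad d\nu=\frac{fh^{-n}\,du}{I},\qquad\text{where } V=V(K),\quad I=\int_{\Sp}fh^{-n}du.\]
Their ratio is
\[w=\frac{d\nu}{d\mu}=\left(\frac q{\bar q}\right)^{n+1},\qquad \bar q=\left(\frac{I}{nV}\right)^{\frac1{n+1}}.\]
Gradients are measured in the centro-affine metric $g=\rr/h$, so that $\langle\nabla y,\nabla z\rangle=h\,\rr^{ij}y_iz_j$. The Hilbert--Brunn--Minkowski operator (see \cite{KM}) is
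\[\Delta z=\tr(\rr^{-1}\rr[hz])-(n-1)z.\]
Since $F\rr^{ij}$ is divergence free, $\int y\Delta z\,d\mu=-\int\langle\nabla y,\nabla z\rangle d\mu$. We write $\|\cdot\|$ and $\|\cdot\|_1$ for the norms of $L^2(\mu)$ and $L^1(\mu)$, and set
\[\DD=\|\nabla w\|^2.\]

As a metric on $\R^n\setminus\{0\}$, the Hessian $D^2\varphi$ equals $dh^2+h^2g$. The measures $\mu$ and $\nu$ are the normalized radial projections of $\det D^2\varphi\,du$ and $f\,du$ from $\{h\leq1\}$. Consequently, when $(K,f)$ is replaced by $(A^{-1}K,f\circ A^{-T})$, the objects $g,\mu,\nu,w$ are transported by $u\mapsto A^Tu/|A^Tu|$, and the numbers $\DD$ and $VI$ do not change.

Along the flow we use the time variable $\tau=-\log|t|$. The two monotone quantities in the next lemma belong to a family found by Andrews \cite{A97}.

\begin{lemma}\label{lem: monotone}
The product $VI$ is non-decreasing along the flow. Moreover $\int\DD\,d\tau\leq C$, where the integral extends over $t_0/2<t<0$.
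\end{lemma}
\begin{proof}
We have $\partial_t\log h=-q$ and $\partial_t\log F=-\Delta q-(n-1)q$. Hence
\[\frac d{dt}\log(VI)=n\int q\,d\nu-n\int q\,d\mu=n\int(q-\bar q)(w-1)\,d\mu\geq0.\]
Next consider
\[\Omega=\int_{\Sp}(fh^{1-n}F)^{\frac12}du=(nVI)^{\frac12}\int\sqrt w\,d\mu\leq(nVI)^{\frac12}.\]
Its derivative is
\[\frac{d\Omega}{dt}=-\frac{(nVI)^{\frac12}}2\int\sqrt w\,\Delta q\,d\mu=\frac{(nVI)^{\frac12}\,\bar q}{4(n+1)}\int w^{\frac1{n+1}-\frac32}|\nabla w|^2d\mu .\]
By Proposition \ref{prop: bounds}, $|t|\bar q\approx w\approx1$ and $VI=nV^2\bar q^{\,n+1}\approx1$. Thus $0<\Omega\leq C$ and $d\Omega/d\tau\geq c\DD$.
\end{proof}

\section{A uniform spectral gap and the longest axis}
Until Proposition \ref{prop: axis} we consider a single body $K\in\mathcal K_0$ and a smooth weight $f$ such that
\begin{equation}\label{e: class}
h\approx F\approx f\approx1\qquad\text{on }\Sp.
\end{equation}
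Then $\mu$ and $\nu$ are comparable to $du$, and $w\approx1$. It is essential that the constants below depend only on $n$ and on the constants in (\ref{e: class}). Test functions on $\Sp$ are extended to be homogeneous of degree zero.

Let $\LL$ be the space of functions $\ell=(v\cdot u)/h$ with $v\in\R^n$. They satisfy $\Delta\ell=-(n-1)\ell$ and $\int\ell\,d\mu=0$. So $\LL$ and the constants lie in the kernel of the symmetric form
\[\QQ(y,z)=\int\langle\nabla y,\nabla z\rangle d\mu-(n-1)\left(\int yz\,d\mu-\int y\,d\mu\int z\,d\mu\right).\]
The next lemma linearizes a sharp stability theorem. Machado and Ramos \cite{MR} obtain an analogous statement for the Brascamp--Lieb inequality in the same way.

\begin{lemma}\label{lem: L1}
For every smooth $z$ with $\int z\,d\mu=0$ there is $\ell\in\LL$ such that $\|z+\ell\|_1^2\leq C\QQ(z,z)$. In particular, $\QQ\geq0$.
\end{lemma}
\begin{proof}
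The theorem of Figalli, Maggi and Pratelli \cite{FMP} gives, for every convex body $L$,
\[\frac1n\int_{\Sp}h_LF_K\,du\geq V(K)^{\frac{n-1}n}V(L)^{\frac1n}\left(1+c_n\min_x\frac{V\big(K\triangle(x+rL)\big)^2}{V(K)^2}\right),\]
where $r^nV(L)=V(K)$. For small $s>0$, apply it to the body $L_s$ with support function $h(1+sz)$. The left side equals $V(K)$, while
\[V(L_s)=V(K)\left(1-\tfrac n2s^2\QQ(z,z)+O(s^3)\right).\]
So $r_s=1+O(s^2)$, and the optimal translation $x_s$ satisfies
\[V\big(K\triangle(x_s+r_sL_s)\big)^2\leq Cs^2V(K)^2\QQ(z,z)+O(s^3).\]
This forces $V(K\triangle(x_s+K))=O(s)$, and hence $x_s=O(s)$. Along a sequence $s\to0$ we have $x_s/s\to v$. Put $\ell=(v\cdot u)/h$. The support function of $x_s+r_sL_s$ is $h+sh(z+\ell)+o(s)$ in $C^2$, so
\[V\big(K\triangle(x_s+r_sL_s)\big)=s\,nV(K)\|z+\ell\|_1+o(s).\]
Let $s\to0$ along this sequence.
\end{proof}

\begin{lemma}\label{lem: nash}
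For every smooth $z$ and every $M>0$,
\[\|z\|^2\leq \frac CM\left(\|z\|^2+\|\nabla z\|^2\right)+CM^{\frac n2}\|z\|_1^2.\]
\end{lemma}
\begin{proof}
Let $\varphi^\ast$ be the Legendre transform of $\varphi$, and define on $\R^n\times\R^n$
\[\Gamma(u,x)=\exp\big(-M(\varphi(u)+\varphi^\ast(x)-x\cdot u)\big)\leq1.\]
The Hessian determinants of $\varphi$ and $\varphi^\ast$ are comparable to $1$. Therefore all their sections of height $s$ have volume comparable to $s^{n/2}$ (see \cite[Chapter 4]{Fig}), and
\[\int_{\R^n}\Gamma\,du\approx\int_{\R^n}\Gamma\,dx\approx M^{-\frac n2}.\]
Let $Z\in C_c^\infty(\R^n\setminus\{0\})$, and let $(\varphi^{ij})$ be the inverse of $D^2\varphi$. For fixed $x$, the Brascamp--Lieb variance inequality \cite{BL} for the measure $\Gamma\,du$ reads
\[\int Z^2\Gamma\,du\leq\frac1M\int\varphi^{ij}Z_iZ_j\Gamma\,du+\frac{\left(\int Z\Gamma\,du\right)^2}{\int\Gamma\,du}.\]
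(The function $\varphi$ is uniformly convex, and its lack of smoothness at the origin is removed by mollification.) The last term is at most $CM^{\frac n2}\int|Z|du\int|Z|\Gamma\,du$. Integrating in $x$, we obtain
\[\int Z^2du\leq\frac CM\int\varphi^{ij}Z_iZ_j\,du+CM^{\frac n2}\left(\int|Z|\,du\right)^2.\]
Take $Z=\chi(h)z$ with a fixed non-zero $\chi\in C_c^\infty(1,2)$. Then $\varphi^{ij}Z_iZ_j=\chi'^2z^2+\chi^2h^{-2}|\nabla z|^2$, and polar coordinates finish the proof.
\end{proof}

\begin{proposition}\label{prop: gap}
If a smooth $z$ is orthogonal in $L^2(\mu)$ to the constants and to $\LL$, then $\|z\|^2+\|\nabla z\|^2\leq C\QQ(z,z)$.
\end{proposition}
\begin{proof}
Let $y=z+\ell$ with $\ell$ from Lemma \ref{lem: L1}. Then $\|\nabla y\|^2=\QQ(z,z)+(n-1)\|y\|^2$. Lemma \ref{lem: nash} with a large fixed $M$ gives $\|y\|^2\leq C\QQ(z,z)$. Finally, $\|z\|\leq\|y\|$ and $\|\nabla z\|^2=\QQ(z,z)+(n-1)\|z\|^2$.
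\end{proof}

We apply the gap to a coordinate of the boundary point $Dh$. Ivaki and Milman \cite{IM} used such test functions to prove uniqueness for isotropic equations. For a unit vector $e$, put
\[\xi=\partial_eh,\qquad b=\frac{h\,\partial_ef}f,\qquad\beta=\min\{\|b\|_1,\|b\|^2\}.\]

\begin{proposition}\label{prop: key}
Let $\ell$ be the orthogonal projection of $\xi$ onto $\LL$ in $L^2(\mu)$. Then
\begin{equation}\label{e: split}
\|\xi-\ell\|^2\leq C(\DD+\beta),
\end{equation}
and
\begin{equation}\label{e: drift}
\left|\int\xi^2(w-1)\,d\mu-\frac1{n(n-2)I}\int_{\Sp}h^{2-n}\partial_e^2f\,du\right|\leq C\left(\DD+\|b\|^2\right).
\end{equation}
\end{proposition}
\begin{proof}
If $G$ is smooth on $\R^n\setminus\{0\}$ and homogeneous of degree $1-n$, the divergence theorem on an annulus gives $\int_{\Sp}\partial_eG\,du=0$. Also, $\xi_i=\rr_{ij}e_j$, where $e_j$ are the tangential components of $e$, and so $\langle\nabla\xi,\nabla y\rangle=h\,\partial_ey$. Taking $G=yfh^{1-n}$, we find for every smooth $y$ that
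\begin{equation}\label{e: weak}
\int\big(\langle\nabla\xi,\nabla y\rangle-(n-1)\xi y\big)\,d\nu=-\int yb\,d\nu.
\end{equation}

Write $\xi=a+\ell+z$ with $a=\int\xi\,d\mu$. We have $|\xi|\leq C$, and on $\LL$ the norm $\|\cdot\|$ is comparable to the supremum norm. Thus $a$, $\ell$ and $z$ are bounded by $C$. From $\QQ\geq0$ we get $\|w-1\|^2\leq\DD/(n-1)$. By the definition of $\beta$, for every $\delta>0$,
\begin{equation}\label{e: beta}
\left|\int yb\,d\nu\right|\leq\delta\|y\|^2+C_\delta\beta\qquad\text{whenever }|y|\leq C.
\end{equation}

The choice $y=1$ in (\ref{e: weak}) gives
\[a=\int\xi(1-w)\,d\mu+\frac1{n-1}\int b\,d\nu.\]
Multiplying by $a$ and using (\ref{e: beta}), we get $a^2\leq C(\DD+\beta)$. The choice $y=(w-1)^2\xi$ gives
\[\|(w-1)\nabla\xi\|^2\leq C\|(w-1)\nabla\xi\|\,\DD^{\frac12}+C(\DD+\beta),\]
and hence $\|(w-1)\nabla\xi\|^2\leq C(\DD+\beta)$. The choice $y=z$ now gives
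\begin{align*}
\QQ(z,z)=\QQ(\xi,z)&=\int(1-w)\big(\langle\nabla\xi,\nabla z\rangle-(n-1)\xi z\big)\,d\mu-\int zb\,d\nu\\
&\leq2\delta\left(\|z\|^2+\|\nabla z\|^2\right)+C_\delta(\DD+\beta).
\end{align*}
For small $\delta$, Proposition \ref{prop: gap} yields $\|z\|^2\leq C(\DD+\beta)$. This proves (\ref{e: split}).

For any $y=(v\cdot u)/h\in\LL$ we have $h\,\partial_ey=v\cdot e-\xi y$. The divergence theorem on $K$ gives $n\int\xi y\,d\mu=v\cdot e$. So (\ref{e: weak}) becomes
\begin{equation}\label{e: KW}
n\int\xi y\,(w-1)\,d\mu=\int yb\,d\nu\qquad(y\in\LL).
\end{equation}
When $w=1$ this is the obstruction of \cite{CW}. Take $y=\ell$, and then replace $\ell$ by $\xi$ on both sides. By (\ref{e: split}), the error is at most
\[C\|\xi-\ell\|\left(\|w-1\|+\|b\|\right)\leq C(\DD+\|b\|^2).\]
Finally, the choice $G=h^{2-n}\partial_ef$ shows that
\[(n-2)I\int\xi b\,d\nu=\int_{\Sp}h^{2-n}\partial_e^2f\,du.\]
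This proves (\ref{e: drift}).
\end{proof}

We return to the flow. Let $a_1\leq\dots\leq a_n$ be the eigenvalues of $A_t$, and put $\rho=a_n/V(K_t)^{1/n}$. By Proposition \ref{prop: bounds},
\begin{equation}\label{e: rho}
\rho\approx\frac{\diam K_t}{V(K_t)^{1/n}},\qquad\rho^n\approx\frac{a_n^{n-1}}{a_1\cdots a_{n-1}}.
\end{equation}

\begin{proposition}\label{prop: axis}
The function $\rho$ is locally Lipschitz. For almost every $t\in(t_0/2,0)$, if $e$ is a unit eigenvector of $A_t$ for $a_n$, then
\[\left|\frac{d\log\rho}{d\tau}+\kappa\int_{\Sp}\tilde h^{2-n}\partial_e^2\tilde f\,du\right|\leq C\left(\DD+\int_{\Sp}|\partial_e\tilde f|^2du\right)\]
with a number $\kappa=\kappa(t)\approx1$.
\end{proposition}
\begin{proof}
We have $\rho^2=\max_{|e|=1}m_e$, where $m_e=V^{-\frac{n+2}n}\int_{K_t}(x\cdot e)^2dx$. So $\rho$ is locally Lipschitz, and wherever it is differentiable, $(\rho^2)'=m_e'$ for each maximizing $e$. For fixed $e$,
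\[\int_{K_t}(x\cdot e)^2dx=\frac{nV}{n+2}\|\xi\|^2,\qquad\frac d{dt}\int_{K_t}(x\cdot e)^2dx=-nV\int\xi^2q\,d\mu.\]
Together with $\frac d{dt}\log V=-n\int q\,d\mu$, this gives
\[\frac{d\log m_e}{d\tau}=-(n+2)|t|\bar q\int\left(\frac{\xi^2}{\|\xi\|^2}-1\right)w^{\frac1{n+1}}d\mu.\]
Since $e$ is an eigenvector of $A_t$, the function $\xi$ is transported to $a_n\tilde\xi$. We may thus evaluate the integral on the normalized pair, which satisfies (\ref{e: class}) and $\|\tilde\xi\|^2=\frac{n+2}n$. Expanding $w^{\frac1{n+1}}$ at $w=1$, we obtain
\[\left|\frac{d\log m_e}{d\tau}+\frac{n|t|\bar q}{n+1}\int\tilde\xi^2(\tilde w-1)\,d\tilde\mu\right|\leq C\|w-1\|^2\leq C\DD.\]
Now apply (\ref{e: drift}), noting that $|t|\bar q\approx\tilde I\approx1$.
\end{proof}

\section{Proof of the main Theorem}
From now on constants may depend on $f$ and on the solution.

\begin{proof}[Proof of (1)]
The volume was estimated in Proposition \ref{prop: bounds}. Define
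\[\eta(\rho)=\rho^{-3}\log(2+\rho)\quad(n=3),\qquad\eta(\rho)=\rho^{-\frac{2n}{n-1}}\quad(n\geq4).\]
Use coordinates in which $A_t$ is diagonal, and let $\alpha_i=a_n/a_i$. Since $Df$ and $D^2f$ are homogeneous of degrees $-1$ and $-2$,
\[|\partial_n\tilde f|^2+|\partial_n^2\tilde f|\leq\frac C{a_n^2|A_t^{-1}u|^2}=\frac C{\sum_i\alpha_i^2u_i^2}.\]
We claim that $J=\int_{\Sp}(\sum_i\alpha_i^2u_i^2)^{-1}du\leq C\eta(\rho)$. Recall from (\ref{e: rho}) that $\alpha_1\cdots\alpha_{n-1}\approx\rho^n$. For $n\geq4$ the claim follows from
\[\sum_i\alpha_i^2u_i^2\geq\prod_{i<n}|\alpha_iu_i|^{\frac2{n-1}},\]
because $\prod_{i<n}|u_i|^{-\frac2{n-1}}$ is integrable on $\Sp$. For $n=3$, write $J$ as a Gaussian integral over $\R^3$ and use $1/x=\int_0^\infty e^{-sx}ds$. As $\alpha_1\geq\alpha_2\geq\alpha_3=1$,
\[J=c\int_0^\infty\prod_{i=1}^3(1+s\alpha_i^2)^{-\frac12}ds\leq\frac C{\alpha_1^2}+\frac C{\alpha_1\alpha_2}\int_{\alpha_1^{-2}}^\infty\frac{ds}{s\sqrt{1+s}}\leq C\,\frac{1+\log\alpha_1}{\alpha_1\alpha_2}.\]
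This proves the claim. Proposition \ref{prop: axis} now gives
\[\left|\frac{d\log\rho}{d\tau}\right|\leq C_1\DD+C\eta(\rho).\]

Fix $\tau_1$, and for $\tau\geq\tau_1$ put $y=\rho\exp(-C_1\int_{\tau_1}^\tau\DD)$. By Lemma \ref{lem: monotone}, $y\approx\rho$, so $\eta(y)\approx\eta(\rho)$. With $H(y)=\int_0^y\frac{dx}{x\eta(x)}$ we obtain $\frac d{d\tau}H(y)\leq C$. Since $H^{-1}(s)\approx R_n(s)$ for large $s$, it follows that $\rho\leq CR_n(\tau)$ for large $\tau$. For an ancient solution the same argument applies with $-\tau$ in place of $\tau$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $t_j\to0$ or $t_j\to-\infty$. Since $\DD$ is integrable in $\tau$, there are times $t_j'$ with $t_j'/t_j\to1$ and $\DD(t_j')\to0$. Put
\[L_j=A_{t_j}^{-1}K_{t_j'},\qquad P_j=a_1(t_j)A_{t_j}^{-1},\qquad f_j=f\circ P_j=\tilde f_{t_j}.\]
By Proposition \ref{prop: bounds}, $|\partial_\tau\log h|\leq C$. So the Hausdorff distance between $L_j$ and $\tilde K_{t_j}$ tends to zero, and the pairs $(L_j,f_j)$ satisfy (\ref{e: class}) uniformly. Pass to a subsequence along which $L_j$ converges to a convex body $L$, and the eigenvalues and orthonormal eigenbases of $P_j$ converge. Then $P_j\to P$, a symmetric matrix of norm one. Let $E$ be its range, and let $\varphi=h_L^2/2$.

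We have $f_j\to f\circ P$ pointwise off $E^\perp$, and $w_j\to1$ in $L^2(\Sp)$. By (\ref{e: q}), $\det D^2(h_{L_j}^2/2)=c_jf_j/w_j$ with constants $c_j\approx1$. The weak continuity of Monge--Amp\`ere measures gives, in the sense of Aleksandrov,
\begin{equation}\label{e: limit}
\det D^2\varphi=c\,f\circ P\qquad\text{in }\R^n.
\end{equation}

Let $e\in E^\perp$ belong to the limiting eigenbasis. It is the limit of unit eigenvectors $e_j$ of $P_j$ with eigenvalues $\varepsilon_j\to0$. If $e_j'$ is a unit eigenvector with eigenvalue $1$, then
\[|\partial_{e_j}f_j(u)|\leq\frac{C\varepsilon_j}{|P_ju|}\leq\frac{C\varepsilon_j^{1/2}}{|u\cdot e_j|^{1/2}\,|u\cdot e_j'|^{1/2}}.\]
So $\partial_{e_j}f_j\to0$ in $L^1(\Sp)$, and the right side of (\ref{e: split}) tends to zero. Since $Dh_{L_j}\to Dh_L$ boundedly and almost everywhere, there is $v\in\R^n$ with $\partial_e\varphi=v\cdot u$ almost everywhere. By linearity in $e$, there is a bilinear form $\mathcal B$ on $E^\perp\times\R^n$ such that $\partial_e\varphi(u)=\mathcal B(e,u)$. Integration gives
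\[\varphi(u+e)=\varphi(u)+\mathcal B(e,u)+\tfrac12\mathcal B(e,e)\qquad(u\in\R^n,\ e\in E^\perp).\]
Taking $u=0$ shows that $\mathcal B(e,e)=2\varphi(e)>0$ for $e\neq0$. Hence $W=\{u:\mathcal B(\cdot,u)=0\}$ is a complement of $E^\perp=\ker P$.

Let $T_1:E\to W$ be a positive multiple of the inverse of $P|_W$. Choose $T_2\in GL(E^\perp)$ with $\varphi(T_2u'')=|u''|^2/2$, and put $Tu=T_1u'+T_2u''$. Then
\[\varphi(Tu)=\varphi_0(u')+\tfrac12|u''|^2,\qquad\varphi_0=\varphi\circ T_1,\]
and $f(PTu)=f(u')$. The subdifferential of this sum is the product of the two subdifferentials. So (\ref{e: limit}) gives $\det D^2\varphi_0=c'f$ in $E$, and we choose the multiple in $T_1$ to make $c'=1$.

The function $\varphi_0$ is convex, positive off the origin and homogeneous of degree two. Thus $\varphi_0=h_N^2/2$ for a convex body $N\subset E$ with the origin in its relative interior. If $\dim E=1$, the equation says that $h_N^2=f$ on $\Sp\cap E$. If $\dim E\geq2$, we use Caffarelli's theorems (see \cite[Chapter 4]{Fig}): an Aleksandrov solution on a bounded convex domain, with constant boundary values and density between positive constants, is strictly convex, and it is smooth wherever the density is smooth. Applied on sublevel sets, they show that $\varphi_0$ is smooth off the origin. In both cases $N$ is an $E$-profile. Finally, $T^TA_{t_j}^{-1}K_{t_j}\to T^TL=N\oplus_2B$.
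\end{proof}

For the last statement we need solutions that collapse in a prescribed way. Fix $1\leq k<n$ and write $u=(u',u'')\in\R^k\times\R^{n-k}$.

\begin{lemma}\label{lem: examples}
Let $\mathcal G\subset O(k)$ be a group acting irreducibly on $\R^k$; it may be trivial if $k=1$. Suppose that $f$ is invariant under $\mathcal G\times O(n-k)$, and that $u''\cdot D_{u''}f$ is non-positive and not identically zero. Then the solution starting from a ball has $A_t=\operatorname{diag}(a'\,\mathrm{Id}_k,a''\,\mathrm{Id}_{n-k})$, and $a'/a''\to0$ as $t\to0$.
\end{lemma}
\begin{proof}
By uniqueness, the solution and its final point are invariant under the group. This gives the form of $A_t$. If $a'/a''\not\to0$, the proof of (2) produces a limit with $E=\R^n$ or with $E=\{0\}\times\R^{n-k}$.

In the first case there is $N\in\mathcal K_0$ with $w=1$ for the weight $f$. Apply the identity (\ref{e: KW}) with $e=v$ running through an orthonormal basis of $\{0\}\times\R^{n-k}$, and add. This gives $\int_{\Sp}h_N^{-n}\,u''\cdot D_{u''}f\,du=0$, a contradiction.

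In the second case $f$ equals a constant $m$ on $E\setminus\{0\}$. For $u''\neq0$, the function $s\mapsto f(u',su'')$ is non-increasing on $(0,\infty)$ and tends to $m$, so $m=\min f$. The right side of (\ref{e: limit}) is constant. By the J\"orgens--Calabi--Pogorelov theorem (see \cite{Fig}), $\varphi$ is a quadratic polynomial, so $L$ is a centered ellipsoid. Therefore $VI\to mnV(B)^2$ along the sequence. The initial ball has support function $r(1+x\cdot u)$ with $|x|<1$, and Jensen's inequality shows that initially
\[VI=V(B)\int_{\Sp}f\,(1+x\cdot u)^{-n}du>mnV(B)^2.\]
This contradicts Lemma \ref{lem: monotone}.
\end{proof}

\begin{proof}[Proof of (3)]
The homogeneous extension of $2-u_n^2$ is $1+|u'|^2/|u|^2$, where $u'\in\R^{n-1}$. Lemma \ref{lem: examples} applies with $k=n-1$, so $\varepsilon=a'/a''\to0$. By (\ref{e: rho}), $\eta(\rho)\approx\varepsilon^2\log(1/\varepsilon)$ if $n=3$, and $\eta(\rho)\approx\varepsilon^2$ if $n\geq4$. With $\Theta=|u'|^2+\varepsilon^2u_n^2$ we have $\tilde f=1+|u'|^2/\Theta$, and
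\[-\partial_n^2\tilde f=\frac{2\varepsilon^2|u'|^2}{\Theta^2}-\frac{8\varepsilon^4u_n^2|u'|^2}{\Theta^3},\qquad|\partial_n\tilde f|^2\leq\frac{4\varepsilon^4u_n^2|u'|^2}{\Theta^3}.\]
Polar coordinates at the two poles give
\begin{align*}
\int_{\Sp}\frac{\varepsilon^2|u'|^2}{\Theta^2}\,du&\approx\varepsilon^2\int_0^1\frac{s^n\,ds}{(s^2+\varepsilon^2)^2}\approx\eta(\rho),\\
\int_{\Sp}\frac{\varepsilon^4u_n^2|u'|^2}{\Theta^3}\,du&\leq C\varepsilon^4\int_0^1\frac{s^n\,ds}{(s^2+\varepsilon^2)^3}.
\end{align*}
The last expression is $O(\varepsilon^2)$ if $n=3$ and $O(\varepsilon^3)$ if $n\geq4$, so it is $o(\eta(\rho))$ in both cases. Since $\tilde h\approx1$, Proposition \ref{prop: axis} yields, for almost all large $\tau$,
\[\frac{d\log\rho}{d\tau}\geq c\,\eta(\rho)-C_2\DD.\]
As in the proof of (1), the function $y=\rho\exp(C_2\int_{\tau_1}^\tau\DD)$ is comparable to $\rho$, and now $\frac d{d\tau}H(y)\geq c$. Hence $\rho\geq cR_n(\tau)$ for large $\tau$.

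It remains to realize each $k<n$. For $k\geq2$, take $f=1+|u|^{-4}\sum_{i\leq k}u_i^4$, and let $\mathcal G$ be the group of signed permutations. For $k=1$, take $f=1+3s^2+s^3$ with $s=u_1/|u|$, and let $\mathcal G$ be trivial. By Lemma \ref{lem: examples} and the proof of (2), every forward limit of the solution starting from a ball is, up to a linear map, $N\oplus_2B$ with $E=\R^k\times\{0\}$.

For such a limit, the Monge--Amp\`ere measure of $h^2/2$ is $f(u')\,du$. Consider the largest subspace whose translations preserve this measure. It contains $E^\perp$. Its intersection with $E$ is $\mathcal G$-invariant, and is not all of $E$ because $f|_E$ is not constant. So the subspace is exactly $E^\perp$. Its dimension $n-k$ is unchanged under linear transformations of the body, which rules out a representation with a subspace of dimension less than $k$.
\end{proof}

\begin{thebibliography}{99}
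\bibitem{ACW} J. Ai, K.-S. Chou and J. Wei, \emph{Self-similar solutions for the anisotropic affine curve shortening problem}, Calc. Var. Partial Differential Equations \textbf{13} (2001), 311--337.
\bibitem{A94} B. Andrews, \emph{Harnack inequalities for evolving hypersurfaces}, Math. Z. \textbf{217} (1994), 179--197.
\bibitem{A96} B. Andrews, \emph{Contraction of convex hypersurfaces by their affine normal}, J. Differential Geom. \textbf{43} (1996), 207--230.
\bibitem{A97} B. Andrews, \emph{Monotone quantities and unique limits for evolving convex hypersurfaces}, Internat. Math. Res. Notices (1997), no. 20, 1001--1031.
\bibitem{A00} B. Andrews, \emph{Motion of hypersurfaces by Gauss curvature}, Pacific J. Math. \textbf{195} (2000), 1--34.
\bibitem{AR} B. Andrews and D. Rajpal, \emph{Affine boosted Gauss curvature flow}, arXiv:2611.25390.
\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.
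\bibitem{Chen} S. Chen, \emph{Classifying convex compact ancient solutions to the affine curve shortening flow}, J. Geom. Anal. \textbf{25} (2015), 1075--1079.
\bibitem{CW} K.-S. Chou and X.-J. Wang, \emph{The $L_p$-Minkowski problem and the Minkowski problem in centroaffine geometry}, Adv. Math. \textbf{205} (2006), 33--83.
\bibitem{CZ} K.-S. Chou and X.-P. Zhu, \emph{The curve shortening problem}, Chapman \& Hall/CRC, 2001.
\bibitem{Fig} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, 2017.
\bibitem{FMP} A. Figalli, F. Maggi and A. Pratelli, \emph{A mass transportation approach to quantitative isoperimetric inequalities}, Invent. Math. \textbf{182} (2010), 167--211.
\bibitem{Iv} M. N. Ivaki, \emph{Classification of compact convex ancient solutions of the planar affine normal flow}, J. Geom. Anal. \textbf{26} (2016), 663--671.
\bibitem{IM} M. N. Ivaki and E. Milman, \emph{Uniqueness of solutions to a class of isotropic curvature problems}, Adv. Math. \textbf{435} (2023), 109350.
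\bibitem{JLW} H. Jian, J. Lu and X.-J. Wang, \emph{A priori estimates and existence of solutions to the prescribed centroaffine curvature problem}, J. Funct. Anal. \textbf{274} (2018), 826--862.
\bibitem{KM} A. V. Kolesnikov and E. Milman, \emph{Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc. \textbf{277} (2022), no. 1360.
\bibitem{LT} J. Loftin and M.-P. Tsui, \emph{Ancient solutions of the affine normal flow}, J. Differential Geom. \textbf{78} (2008), 113--162.
\bibitem{LW} J. Lu and X.-J. Wang, \emph{Rotationally symmetric solutions to the $L_p$-Minkowski problem}, J. Differential Equations \textbf{254} (2013), 983--1005.
\bibitem{MR} J. M. Machado and J. P. G. Ramos, \emph{Quantitative stability for the Brascamp--Lieb inequality and moment measures}, arXiv:2511.22636.
\end{thebibliography}

\end{document}
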